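\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\mr}[1]{\mathcal{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pr}[1]{|#1\ra\la #1|}
\newcommand{\Hf}{H_{\mathrm{free}}}
\newcommand{\Ht}{H_{\mathrm{tw}}}

\begin{document}
\title{Elementary matrices and the complexity of gapped spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the time needed to compute the ground state of a quantum spin chain
depends on its spectral gap $\Delta$. Using expanders generated by elementary matrices
and a clock made of free fermions, we encode a Boolean formula with $m$ clauses and at most
one solution in a chain with a unique ground state and gap $1/(m\,\mathrm{polylog}\,m)$.

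It follows that time $\exp(\Delta^{-1+\epsilon})\,\mathrm{poly}(n)$ does not suffice for chains of
length $n$, unless 3-SAT can be solved in time $\exp(m^{1-\epsilon+o(1)})$. We also give an
algorithm with running time $\exp(O(\Delta^{-1}\log^5 n))$. Under this assumption on 3-SAT,
the optimal power of $1/\Delta$ in the exponent is therefore one.
\end{abstract}

{
\renewcommand{\thetheorem}{\arabic{theorem}}
\section*{Introduction}

Ground states of one-dimensional quantum systems can be computed in polynomial time when the
spectral gap is constant. This was proved by Landau, Vazirani and Vidick~\cite{LVV}; see
also~\cite{H1,ALVV}. When the gap is inverse polynomial the problem is hard, by the work of
Schuch, Cirac and Verstraete~\cite{SCV}. This paper concerns the rate at which the
problem becomes hard as the gap closes.

\begin{definition}
A \emph{chain} of length $n$ and local dimension $d$ is an operator
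$H=\sum_{x=1}^{n-1}h_x$ on $(\C^d)^{\otimes n}$, where $0\leq h_x\leq 1$ acts on the sites $x,x+1$.
It has \emph{gap at least} $\Delta>0$ if its two lowest eigenvalues, counted with multiplicity,
differ by at least $\Delta$. In particular its ground state is unique.
\end{definition}

The dimension $d$ is always fixed, and the entries of the $h_x$ are complex rational numbers
with $\mathrm{poly}(n)$ digits. We prove lower bounds for a very weak form of computing the ground state.

\begin{definition}
In the \emph{ground state problem} one is given a number $\Delta$, a chain with gap at least $\Delta$,
and a projection $\Pi$ acting on one site. The expectation of $\Pi$ in the ground state is promised to be
at least $2/3$ or at most $1/3$, and one has to decide which is the case.
\end{definition}

The running times in~\cite{LVV,H1} are doubly exponential in $1/\Delta$. The method of Arad, Landau,
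Vazirani and Vidick~\cite{ALVV} avoids the net argument responsible for this, and for
frustration-free chains it takes time $2^{O(1/\Delta^2)}\mathrm{poly}(n)$. For the same
class Huang~\cite{H2} gave an algorithm with running time $n^{O(1/\Delta)}$.

In the other direction, reductions such as the one in~\cite{SCV} give an inverse polynomial gap,
and hence conditional lower bounds $\exp(\Delta^{-c})$ for some small $c$. They use a
Feynman--Kitaev clock, which diffuses along the chain. A clock of this kind which reads $m$ bits has
gap $O(m^{-2})$, so a different mechanism is needed to pass $c=1/2$. Our main result is a reduction which
loses only logarithms.

\begin{theorem}
\label{main}
There are constants $d$ and $c>0$ and a polynomial time algorithm with the following property.
Given a 3-CNF formula $\varphi$ with $m\geq 2$ clauses and at most one satisfying assignment,
it outputs an instance of the ground state problem of local dimension $d$ and length $O(m\log m)$, with
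$$
\Delta\geq \frac{c}{m\log^{14}m}.
$$
The expectation of $\Pi$ is at least $2/3$ if $\varphi$ is satisfiable, and at most $1/3$ otherwise.
\end{theorem}

The proof has two parts. In the first, all long range constraints of $\varphi$ are expressed by
$21$ unitaries, each a product of commuting local gates. This rests on Kassabov's
observation~\cite{K} that elementary matrices over a matrix ring give boundedly many expanding
generators in unbounded rank. Anshu, Balasubramanian, Haferkamp, Harrow and Tan~\cite{ABHHT}, and
independently Liu and Helsen~\cite{LH}, noticed that such generators are shallow one-dimensional circuits.
The use of expanders to certify a maximally entangled state goes back to~\cite{AHL}.

The second part imposes invariance under these unitaries by a local Hamiltonian with gap nearly $1/n$.
For the circuits considered in~\cite{ABHHT}, this is done there with gap of order $1/n^2$. The authors
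suggest that a free-fermion clock might give $1/n$, and point out that synchronizing its particles is an obstacle.
Our particles stay synchronized because their positions in a Fermi sea fluctuate only logarithmically.
Fermions carrying gates past stationary qubits appear earlier in~\cite{VC,NW}.

\subsection*{Lower bounds.}

Let (H) be the hypothesis that for no $\epsilon>0$ can 3-SAT with $m$ clauses be decided by a bounded
error randomized algorithm in time $\exp(O(m^{1-\epsilon}))$. This is a weakening of the randomized
exponential time hypothesis~\cite{IPZ}; see~\cite{MIT} for lower bounds based on a hypothesis of this type.

\begin{theorem}
\label{lower}
Assume {\rm (H)}, and let $d$ be as in Theorem~\ref{main}. Let $0<\epsilon<a<1$.

a) No randomized algorithm solves the ground state problem in time
$\exp(O(\Delta^{-1+\epsilon}))\,\mathrm{poly}(n)$.

b) No randomized algorithm solves its instances with $\Delta\geq n^{-a}$ in time $\exp(O(n^{a-\epsilon}))$.
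\end{theorem}

The same proof applies to quantum algorithms, if (H) is assumed for them.

\subsection*{A matching algorithm.}

The next result is unconditional and does not assume frustration-freeness. Its proof combines the
Chebyshev construction of~\cite{AKLV} with random sampling of subspaces, as in~\cite{ALVV}.

\begin{theorem}
\label{upper}
For each $d$ there is a randomized algorithm which, given a chain with gap at least
$\Delta\in[1/n,1]$, runs in time $\exp(O(\Delta^{-1}\log^5 n))$. With probability at least $2/3$ it outputs
a matrix product state whose energy is within $n^{-3}$ of the ground energy.
\end{theorem}

Such a state has squared overlap at least $1-n^{-2}$ with the ground state, so it solves the ground state problem.
Thus, under (H), \emph{the complexity of chains with gap $n^{-a}$ is $\exp(n^{a+o(1)})$ for every $0<a<1$}.

We have not optimized the logarithms, and for constant gap the earlier algorithms are faster than ours.
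The chains in Theorem~\ref{main} are frustrated. We do not determine the exponent for frustration-free chains.

\bigskip

The paper is arranged as follows. In Section~\ref{outline} we deduce Theorem~\ref{main} from
Lemmas~\ref{expander} and~\ref{simulation}. The first of these is proved in Section~\ref{relative}.
Section~\ref{fermions} contains estimates for free fermions coupled to a clock, which are used in
Section~\ref{layers} to prove the second. Theorems~\ref{lower} and~\ref{upper} are proved in
Section~\ref{applications}.

\subsection*{Notations}

The letters $c,C$ denote positive constants which may change from line to line, and $n,m$ are assumed large.
Logarithms are natural. The Pauli matrices are denoted by $X$ and $Z$. The \emph{compression} of an operator $H$ to a
subspace with projection $P$ is $PHP$, acting on that subspace.

A \emph{local Hamiltonian} is a sum of terms of bounded norm and bounded range, boundedly many at each site,
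on a line of sites of bounded dimension. It can be turned into a chain at the cost of a constant factor in the gap:
group consecutive sites, equalize the dimensions by adding levels of large constant energy, then shift and rescale.

A \emph{layer} on a line of sites is a product $W=\prod_x g_x$ of commuting Hermitian unitaries,
where the \emph{gate} $g_x$ acts on the sites $x,x+1$.
}

\section{Proof of Theorem~\ref{main}}
\label{outline}

A \emph{register} of length $l$ consists of $l$ slots of two qubits each. Its basis vectors are
$|a,b\ra$ with $a,b\in\F_2^l$, and slot $j$ holds $a_j,b_j$. Let $T$ be the matrix given by
$(Tb)_j=b_{j+1}$, where $b_{l+1}=0$. Let $U_1,\dots,U_4$ permute the basis by sending $(a,b)$ to
$$
(b,a),\qquad (a+b,b),\qquad (a+Tb,b),\qquad (a+T^tb,b),
$$
respectively. Let $U_5$ and $U_6$ be $X$ and $Z$ on the qubit $a_1$. All the operators $U_i\otimes U_i$ fix the state
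$\Phi=2^{-l}\sum|a,b\ra|a,b\ra$ of two registers. The following is a variant of the depth one quantum expander of~\cite{ABHHT}.

\begin{lemma}
\label{expander}
There is $c>0$, independent of $l$, such that
$$
\sum_{i=1}^6(1-U_i\otimes U_i)\geq c\,(1-\pr{\Phi}).
$$
\end{lemma}

\begin{lemma}
\label{simulation}
Fix $k$, $d_0$ and $\epsilon>0$. Let $W_1,\dots,W_k$ be layers on a line of $n$ data sites of dimension at most $d_0$.
In polynomial time one can construct a local Hamiltonian $H_W$ on $O(n)$ sites, acting on the data and on an
auxiliary space $\mr{A}$, for which there are numbers $E$ and $\Gamma=c/(n\log^{13}n)$ with the following property.

Let $\mr{D}$ be a subspace of the data space which is invariant under all the gates, and let $F\subset\mr{D}$ consist of the
vectors fixed by all $W_i$. Suppose that $\dim F\leq 1$ and that $\sum_i(1-W_i)\geq\epsilon$ on $\mr{D}\ominus F$.
Then $H_W$ preserves $\mr{A}\otimes\mr{D}$. On this space it has $\dim F$ eigenvalues in $[E,E+n^{-2}]$, and all its other eigenvalues are
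at least $E+\Gamma$.
\end{lemma}

\noindent
\textbf{Proof of Theorem~\ref{main}:}
Introduce a new variable $y$. Add the literal $\neg y$ to each clause of $\varphi$, and add the clause
$y\vee\neg v$ for each old variable $v$. The new formula $\varphi'$ has exactly one solution with $y=0$.
Its solutions with $y=1$ are those of $\varphi$.

Let $N=2^r=O(m)$ be at least the number of occurrences of variables in $\varphi'$. List these occurrences once
clause by clause and once variable by variable, padding both lists with dummy entries to length $N$.
The two lists differ by a permutation of $\{0,\dots,N-1\}$. By a theorem of Bene\v{s}~\cite{Be}, any such permutation
can be written in polynomial time as $\pi_{R-1}\cdots\pi_0$, where $R=2r-1$ and
$$
\pi_t(i)-i\in\{0,\pm e_t\}\quad\mbox{for all } i,
$$
for suitable integers $1\leq e_t\leq N/2$.

Place a bit $z_{t,i}$ at the site $4Nt+i$, for $0\leq t\leq R$ and $0\leq i<N$. Let $H_{\rm cl}$ be the diagonal operator
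which counts violations of the following conditions: the bits $z_{0,i}$ satisfy the clauses, the dummy ones vanish, and
neighboring bits $z_{R,i}$ which belong to the same variable agree. It is a local Hamiltonian. The solutions of $\varphi'$ correspond
bijectively to the assignments $z$ with $H_{\rm cl}=0$ and
\begin{equation}
\label{copy}
z_{t+1,\pi_t(i)}=z_{t,i}\qquad\mbox{for all } t<R \mbox{ and all } i.
\end{equation}

We now express~(\ref{copy}) by layers. Fix $\sigma\in\{-1,0,1\}$. Choose nondecreasing sequences of sites
$\alpha(1),\dots,\alpha(l)$ and $\beta(1),\dots,\beta(l)$, with steps $0$ or $1$ and with each value repeated a bounded number of times,
such that the pairs $(\alpha(j),\beta(j))$ include all the pairs
\begin{equation}
\label{pairs}
\left(4Nt+i,\ 4N(t+1)+i+\sigma e_t\right),\qquad 0\leq t<R,\ 0\leq i<N.
\end{equation}
This is possible. For fixed $t$ both sequences advance together. Between consecutive values of $t$, the sequence $\alpha$ has to advance by
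$3N+1$, and $\beta$ by a number differing from this by at most $N/2$.

Take two registers of length $l$. Put slot $j$ of the first at the site $\alpha(j)$, and slot $j$ of the second at $\beta(j)$.
Then the six operators $U_i\otimes U_i$ are layers. To define a seventh, choose an index $j$ for each pair~(\ref{pairs}) with
$\pi_t(i)=i+\sigma e_t$. For each of these indices apply $Z$ to the qubit $a_j$ of the first register if $z_{t,i}=1$, and apply $Z$ to the
qubit $a_j$ of the second register if $z_{t+1,\pi_t(i)}=1$. Call this layer $W$.

Fix the bits $z$. If the equations~(\ref{copy}) belonging to $\sigma$ hold, then $W\Phi=\Phi$. Otherwise $W\Phi\perp\Phi$,
because a nontrivial product of $Z$'s is traceless. In the second case $\la\xi,W\xi\ra\leq 3\eta$ for every unit vector $\xi$ at distance $\eta$ from
$\C\Phi$. So by Lemma~\ref{expander} the operator $(1-W)+\sum_i(1-U_i\otimes U_i)$ is bounded below by a positive constant.

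Doing this for the three values of $\sigma$, with separate registers, gives $21$ layers on $n=\Theta(m\log m)$ sites.
The space $\mr{D}_z$ on which the bits equal $z$ satisfies the assumptions of Lemma~\ref{simulation}, with an absolute constant $\epsilon$.
We have $\dim F=1$ if~(\ref{copy}) holds, and $F=0$ otherwise. Let $\Pi$ be the projection onto the value $1$ of a bit
which holds an occurrence of $y$, and put
$$
H=H_W+H_{\rm cl}+\tfrac{\Gamma}{2}(1-\Pi).
$$
This operator preserves each $\mr{A}\otimes\mr{D}_z$. The solution with $y=0$ contributes one eigenvalue in
$E+\Gamma/2+[0,n^{-2}]$. A solution with $y=1$, if there is one, contributes one eigenvalue in $E+[0,n^{-2}]$.
All other eigenvalues are at least $E+\Gamma$.

Hence $H$ has gap at least $\Gamma/3\geq c/(m\log^{14}m)$. In its ground state $\Pi=1$ if $\varphi$ is satisfiable and $\Pi=0$ otherwise.
Finally turn $H$ into a chain and round its entries to precision $n^{-4}$. The rounding has norm $O(n^{-3})=o(\Gamma)$,
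so it changes the gap by a factor $1+o(1)$ and the ground state by $o(1)$. $\square$

\section{Expansion of elementary matrices}
\label{relative}

The argument below is the valuation argument which Burger~\cite{Bur}, Shalom~\cite{Sh} and Kassabov~\cite{K} use to prove relative
property~\emph{T}.

\medskip
\noindent
\textbf{Proof of Lemma~\ref{expander}:}
Identify states of two registers with operators on one, with the normalized Hilbert--Schmidt norm.
Then $\Phi$ is the identity and $U_i\otimes U_i$ is conjugation by $U_i$. A unit vector orthogonal to $\Phi$ has the form
$$
\xi=\sum_{(u,v)\neq(0,0)}\xi(u,v)X^uZ^v,\qquad u,v\in\F_2^l\oplus\F_2^l.
$$
Suppose that each of the six conjugations moves $\xi$ by at most $\eta\leq 1$. It is enough to bound $\eta$ from below.

Conjugation by a linear permutation $g$ sends $X^uZ^v$ to $X^{gu}Z^{(g^t)^{-1}v}$. Let $\nu$ be the distribution of $u=(a,b)$ under
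$|\xi(u,v)|^2$. Then $|\nu(gS)-\nu(S)|\leq 2\eta$ for each set $S$ and each of our four permutations $g$.
Conjugation by $U_6$ multiplies $\xi(u,v)$ by $(-1)^{a_1}$, so $\nu(a_1\neq0)\leq\eta^2/4$. Using $U_1$, we see that
$D=\{a_1\neq 0\mbox{ or }b_1\neq0\}$ has measure $O(\eta)$.

Let $\mathrm{val}(a)$ be the least $j$ with $a_j\neq0$, and let $\mathrm{val}(0)=\infty$. Divide the nonzero vectors outside $D$ into
sets $S_>$, $S_=$, $S_<$ by comparing $\mathrm{val}(a)$ with $\mathrm{val}(b)$. Then
$$
U_1S_>=S_<,\qquad U_2S_>\subset S_=,\qquad U_3(S_>\cup S_=)\subset S_<\cup D.
$$
The first and third relations give $\nu(S_=)\leq\nu(D)+4\eta$. The first two then show that $S_>$ and $S_<$ also have measure $O(\eta)$.
Thus $u\neq0$ with probability $O(\eta)$.

On $v=(a,b)$ the operators $U_1,U_2,U_4$ act by $(b,a)$, $(a,b+a)$ and $(a,b+Ta)$. The same argument, with $U_5$ in place of $U_6$ and
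with $a,b$ interchanged, shows that $v\neq0$ with probability $O(\eta)$. Therefore $1=O(\eta)$. $\square$

\section{Free fermions coupled to a clock}
\label{fermions}

We first describe the idea behind Lemma~\ref{simulation}. Wires filled with fermions run along the data, and some of the fermions are marked.
A marked fermion applies gates to the data which it passes. Moving $O(\log n)$ fermions from one end of a wire to the other
advances all the marked fermions at once, and this can be done at the energy scale $1/(n\,\mathrm{polylog}\,n)$.
A second wire then switches the gates off while the first moves back. In this section we study the wires without the marks.

Let $M=16\lceil A\log n\rceil$, where the constant $A$ is chosen in Lemma~\ref{rigid}. Let $K$ be the multiple of $M$ with
$n+8M\leq K<n+9M$. A \emph{wire} has sites $1,\dots,2K-1$, each empty or occupied by one particle. For each $1\leq i\leq k$ and each
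\emph{offset} $o\in\{0,M/4,M/2,3M/4\}$ we take two wires, called the \emph{driver} and the \emph{switch} of $(i,o)$.
The wires are folded: site $x$ is placed at the position $\min(x,2K-x)$ of the line. So all their ends are next to position $0$.

\subsection{The clock}

The states of the clock form a graph made of $k$ cycles through a common base vertex. The $i$-th cycle consists of four
\emph{rounds} $(i,o)$, one for each offset. A round consists of four \emph{legs}, named
\begin{center}
driver forward,\quad switch forward,\quad driver backward,\quad switch backward.
\end{center}
The current round and leg are stored at position $0$. The positions $1,\dots,M/2$ hold a tape $1^w0^{M/2-w}$, which is blank at the start of a leg.
There is also a head at some position $u\geq0$, in one of the modes \emph{out}, \emph{back}, \emph{hold}, \emph{erase}.

During a leg the head makes $M/2$ trips. On each trip it walks from $0$ in mode \emph{out}. On stepping onto the first zero it changes this to one and
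enters mode \emph{back}. It then walks to $0$, where it enters mode \emph{hold} and then mode \emph{out}.
After the last trip it walks to the end of the tape, enters mode \emph{erase}, and returns to $0$, erasing each site as it leaves it.
One more step starts the next leg. The base vertex is a special state of position $0$, with a blank tape.

The states occurring in a leg are those with $u\leq w$ which also satisfy $w\geq1$ in modes \emph{back} and \emph{hold},
$u=0$ in mode \emph{hold}, and $u=w$ in mode \emph{erase}. If we flag the sites to the left of the head, then these conditions, the form of the tape and the
uniqueness of the head are constraints on neighboring sites. The edges of the graph are exactly the applications of the above local rules
between two states satisfying the constraints. The number of vertices is $Q=\Theta(M^2)$.

The two edges at a \emph{hold} state are called \emph{transfer edges}. In a forward leg, the first takes a particle from site $2K-1$ of the
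wire named by the leg, and the second puts it at site $1$. In a backward leg the two ends are interchanged. Let $a_x$ remove a particle from site $x$.
For an edge $s\to s'$ put $O_{ss'}=\sqrt K a_x$ or $\sqrt K a_x^*$ if it is a transfer edge, and $O_{ss'}=1$ otherwise. Define
$\Hf=H_0+V$, where
$$
H_0=\mathrm{const}-\sum_{\rm wires}\sum_x(a_x^*a_{x+1}+a_{x+1}^*a_x),
$$
$$
V=\kappa\Big(\sum_s\deg(s)\pr{s}-\sum_{s\to s'}\big(|s'\ra\la s|\otimes O_{ss'}+\mathrm{h.c.}\big)\Big),
\qquad \kappa=\frac{\delta}{Q^2K\log K}.
$$
The constant makes the least eigenvalue of $H_0$ zero, and $\delta>0$ is a small constant.

The number of particles of each wire, including one held by the head, is conserved. Let $\Omega$ be the set of configurations
of the clock and the wires in which all these numbers equal $K$. Define the twisted operator $\Ht$ on $\ell^2(\Omega)\otimes\mr{D}$ in the same way as $\Hf$,
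but with $O_{ss'}=W_i$ on the last edge of the $i$-th cycle.

\subsection{The spectral gap}

By the Jordan--Wigner transformation, a wire is a system of free fermions $c_p$ with modes and energies
$$
u_p(x)=K^{-1/2}\sin\frac{\pi px}{2K},\qquad \varepsilon_p=-2\cos\frac{\pi p}{2K},\qquad 1\leq p\leq 2K-1.
$$
Here $\varepsilon_K=0$ and $|\varepsilon_p|\geq2|p-K|/K$. Put $b_p=c_p^*$ for $p<K$ and $b_p=c_p$ for $p\geq K$. Summing over the wires as well, we write
$$
H_0=\sum_{p\neq K}|\varepsilon_p|\,b_p^*b_p,\qquad \mr{N}=\sum_{p\neq K}b_p^*b_p,\qquad\mbox{so that}\quad H_0\geq\frac2K\mr{N}.
$$
Each wire has two ground states, with $K-1$ and $K$ particles. By the Perron--Frobenius theorem they can be taken with positive coefficients. Let $\psi_0$ be the product
of the uniform superposition of the clock states with the $K$-particle ground states of all the wires.

\begin{lemma}
\label{gap}
For small $\delta$ the operator $\Hf$ has a unique ground state $\psi$, with energy $E\leq0$. It is positive on $\Omega$ and vanishes elsewhere, and
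$\|\psi-\psi_0\|^2\leq C\delta$, with $C$ independent of $\delta$. For some $\gamma\geq c/(n\log^9n)$ we have
$$
\Hf-E\geq\gamma(1-\pr{\psi}),\qquad \Ht-E\geq\gamma(1-\pr{\psi}\otimes P_F),
$$
where $P_F$ is the projection onto $F$.
\end{lemma}
\textbf{Proof:}
At an end of a wire, $\sqrt K a_x$ equals $\sum_p\sin(\pi px/2K)\,c_p$, up to a sign and a parity operator.
Write $V=V_0+V_1$, where $V_0$ is obtained by keeping only the term $p=K$ in these sums. Then $V_0$ commutes with $\mr{N}$ and $H_0$.
Also $V_0\geq0$, since each $O_{ss'}$ has been replaced by a contraction.

The first transfer edges of a given leg together form a partial isometry of the clock space, and so do the second ones.
Hence $V_1=Y+Y^*$, where $Y$ is a sum of boundedly many operators $\kappa\sum_{p\neq K}B_pb_p$, and the $B_p$ are contractions commuting with $\mr{N}$.
In particular $Y$ lowers $\mr{N}$ by one. Since $\sum_{p\neq K}1/|\varepsilon_p|=O(K\log K)$, the Cauchy--Schwarz inequality gives
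\begin{equation}
\label{form}
\|Y\xi\|^2\leq\theta^2\la\xi,H_0\xi\ra,\qquad \theta^2=C\kappa^2K\log K=C\delta\kappa/Q^2.
\end{equation}
Therefore $H_0+V\geq H_0/2+V_0-2\theta^2$. All this holds for $\Ht$ too.

Where $\mr{N}\geq1$, we have $H_0/2+V_0\geq1/K$. Consider the space $\mr{N}=0$. The matrix element of $\sqrt Ka_x$ between the two ground
states of a wire is $1$, since it is nonnegative and has modulus $1$. So if all particle numbers are $K$, then $V_0/\kappa$ is the Laplacian of the clock graph.
Its kernel is $\C\psi_0$, and its next eigenvalue is at least $Q^{-2}$. For other particle numbers it is the compression of this Laplacian to a
proper subset of the vertices, which is at least $Q^{-2}$.

On $\ell^2(\Omega)\otimes F$ the twisted operator coincides with the untwisted one. Let $f$ be a function from the clock graph to $\mr{D}\ominus F$, with energy $e$ for the twisted
Laplacian. Let $f_0$ be its value at the base. Going around the cycles gives $\|f(s)-f_0\|^2\leq Qe$ and $\|W_if_0-f_0\|^2\leq Qe$.
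By the assumption on the $W_i$, we get $\|f_0\|^2\leq CQe$, and so $\|f\|^2\leq CQ^2e$.

Thus $H_0/2+V_0\geq2\gamma$ on the orthogonal complement of $\psi_0$, respectively $\psi_0\otimes F$, where $\gamma=c\kappa/Q^2$.
Choose $\delta$ so that $2\theta^2\leq\gamma$. Since $\la\psi_0,\Hf\psi_0\ra=0$, the least eigenvalue $E$ of $\Hf$ lies in $[-2\theta^2,0]$.
All its other eigenvalues, and those of $\Ht$ on $\ell^2(\Omega)\otimes(\mr{D}\ominus F)$, are at least $\gamma$. This gives the two inequalities.

The first inequality, applied to $\psi_0$, gives $1-|\la\psi,\psi_0\ra|^2\leq2\theta^2/\gamma\leq C\delta$. Since particle numbers are conserved, $\psi\in\ell^2(\Omega)$.
It is positive there because the off-diagonal entries of $\Hf$ are nonpositive and connect $\Omega$. $\square$

\subsection{Positions of the particles}

Let $\mu=\psi^2$, a probability measure on $\Omega$. Call a configuration \emph{good} if, in each wire and for each $\rho$,
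the $\rho$-th particle, counted from site $1$, is within $M/8$ of the site $2\rho$.

\begin{lemma}
\label{rigid}
If $A$ is large enough, the good configurations have measure at least $1-n^{-8}$.
\end{lemma}
\textbf{Proof:}
Put $\xi=e^{\mr{N}}\psi$. Using~(\ref{form}), $V_0\geq0$ and $E\leq0$, we obtain
\begin{align*}
0=\Re\la e^{2\mr{N}}\psi,(\Hf-E)\psi\ra&=\la\xi,(H_0+V_0-E+\cosh(1)V_1)\xi\ra\\
&\geq\tfrac12\la\xi,H_0\xi\ra-8\theta^2\|\xi\|^2.
\end{align*}
Hence $\la\xi,\mr{N}\xi\ra\leq8K\theta^2\|\xi\|^2\leq\|\xi\|^2/2$. So at least half the weight of $\xi$ lies in $\mr{N}=0$, and $\|\xi\|^2\leq2$.
Let $r=\lceil5\log n\rceil$, and let $\psi'$ be the component of $\psi$ with $\mr{N}\leq r$. Then $\|\psi-\psi'\|\leq2e^{-r}$.

Fix a wire and a site $x$. Let $S$ be the number of particles in $[1,x]$, minus $x/2$. Thus
$$
S=\sum_{p,q}\chi_{pq}c_p^*c_q-x/2,\qquad \chi_{pq}=\sum_{y\leq x}u_p(y)u_q(y),
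$$
and $\chi$ is a projection of rank $x$. Let $\mr{N}'=\sum_pb_p^*b_p$ for this wire, including $p=K$, so that $\mr{N}'\leq\mr{N}+1$.
Express $S$ in terms of the $b_p$, in normal order.

The constant term is $\sum_{p<K}\chi_{pp}-x/2$. It has modulus at most $1/2$, because $u_p^2=u_{2K-p}^2$. The part which preserves $\mr{N}'$ lies between $-\mr{N}'$ and $\mr{N}'$.
The rest is $B+B^*$, where $B=\sum_{p<K\leq q}\chi_{pq}b_pb_q$. For such $p,q$ we have $K<p+q<3K$. The bound $|\sum_{y\leq x}\cos\alpha y|\leq1/|\sin(\alpha/2)|$ then gives
$|\chi_{pq}|\leq C/(q-p)$, and so $\sum_{p<K\leq q}\chi_{pq}^2\leq C\log K$. The norm of $\sum_{q\geq K}\chi_{pq}b_q$ is the $\ell^2$-norm of its coefficients. Hence
$$
\|B\xi'\|\leq\sum_{p<K}\Big(\sum_{q\geq K}\chi_{pq}^2\Big)^{1/2}\|b_p\xi'\|\leq C\sqrt{\log K}\,\la\xi',\mr{N}'\xi'\ra^{1/2}
$$
for every vector $\xi'$.

It follows that $S$ raises $\mr{N}'$ by at most two, and has norm at most $C_1r$ on the space $\mr{N}'\leq3r+1$, where $C_1$ is an absolute constant.
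Therefore $\|S^r\psi'\|\leq(C_1r)^r$, and Markov's inequality gives
$$
\mu(|S|>3C_1r)^{1/2}\leq3^{-r}+2e^{-r}\leq3n^{-5}.
$$
Choose $A$ so that $M/16\geq3C_1r$, and take the union over the $O(n)$ choices of a wire and a site. If the $\rho$-th particle is at $x$, then
$S=\rho-x/2$, so the lemma follows. $\square$

\begin{lemma}
\label{contact}
Let $\delta$ be small enough. Fix a wire belonging to $(i,o)$. For $1\leq j<K$, let $A_j$ be the event that the clock is outside the round $(i,o)$ and
the $j$-th and $(j+1)$-st particles are on adjacent sites. Let $A_0$ be the event that the clock is outside this round and site $1$ is occupied.
Then $\mu(A_j)\geq1/10$ for all $j$.
\end{lemma}
\textbf{Proof:}
Let $\phi$ be the $K$-particle ground state of a wire. Regard it as a function on $\mr{C}=\{1\leq x_1<\dots<x_K<2K\}$, extended by zero to $\Z^K$.
Let $J$ be the adjacency operator of $\Z^K$, and let $\mathbf{e}_j$ be the standard basis. For a suitable $\lambda$ the function $\beta=(J-\lambda)\phi$ vanishes on $\mr{C}$.
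The difference of the translations by $\pm\mathbf{e}_j$ is antisymmetric and commutes with $J$. Hence
$$
\sum_{\mathbf{y}\notin\mr{C}}\beta(\mathbf{y})\phi(\mathbf{y}-\mathbf{e}_j)=\sum_{\mathbf{y}\notin\mr{C}}\beta(\mathbf{y})\phi(\mathbf{y}+\mathbf{e}_j).
$$
If $y_j=y_{j+1}$, the only possible neighbors of $\mathbf{y}$ in $\mr{C}$ are $\mathbf{y}-\mathbf{e}_j$ and $\mathbf{y}+\mathbf{e}_{j+1}$.
So for $1\leq j<K$ the identity reads $I_j=I_{j-1}$, where
$$
I_j=\sum_{x_{j+1}=x_j+1}\phi(\mathbf{x})\big(\phi(\mathbf{x})+\phi(\mathbf{x}+\mathbf{e}_j+\mathbf{e}_{j+1})\big),\qquad I_0=\sum_{x_1=1}\phi(\mathbf{x})^2.
$$
Now $I_0=\sum_{p\leq K}u_p(1)^2\geq1/2$. By Cauchy--Schwarz, $I_j$ is at most twice the $\phi^2$-probability that $x_{j+1}=x_j+1$.
This probability is therefore at least $1/4$. At least half of the clock states are outside the given round, so $A_j$ has $\psi_0^2$-measure at least $1/8$.
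It remains to use $\|\psi-\psi_0\|^2\leq C\delta$. $\square$

\section{Imposing invariance under layers}
\label{layers}

In this section we prove Lemma~\ref{simulation}. Put the data at the positions $4M+1,\dots,4M+n$. Write $g_{i,x}$ for the gate of $W_i$ on the positions
$x,x+1$, and put $g_{i,x}=1$ for all other $x$.

\subsection{The Hamiltonian}

Consider a wire with offset $o$. For each $\ell\equiv o\pmod M$ with $M\leq\ell\leq K-M$, define two intervals of its sites, the \emph{cell} and the \emph{zone} of $\ell$:
$$
(2\ell-M/2,\ 2\ell+3M/2]\qquad\mbox{and}\qquad[2\ell+M/4,\ 2\ell+3M/4).
$$
The cells of a wire are disjoint and avoid its ends. Each $x$ with $g_{i,x}\neq1$ is less than $K$ and lies in a zone for exactly one offset.

A particle is now either a \emph{marker} or an ordinary particle carrying a qubit. In mode \emph{hold} the head carries a qubit too.
Each site of a cell which does not contain a marker has a flag, \emph{before} or \emph{after}. We require that there are no markers outside the cells, and that each cell reads
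\begin{center}
before, \dots, before, marker, after, \dots, after,
\end{center}
where either run may be empty. These constraints, like those of the clock, involve only neighboring sites. The Hamiltonian $H_W$ is the sum of three parts.

\medskip
\noindent
\emph{Penalties.} This part counts the violated constraints.

\medskip
\noindent
\emph{Moves.} This part consists of the terms of $\Hf$, written as local rules. Particles take their qubits along, and a hopping marker updates the flags.
A move is made only if the constraints involving the changed sites hold both before and after it. In particular, markers do not leave their cells.

The data enter in just one way. Suppose that a marker of the driver of $(i,o)$ hops between $x$ and $x+1$, where $x$ is in the zone of its cell.
Then $g_{i,x}$ is applied, provided that the marker of the switch of $(i,o)$ in the same cell is at a site $\leq x$.
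This last condition can be read from site $x$ of the switch.

\medskip
\noindent
\emph{Checks.} This part will force the right particles to be the markers. Put
$$
\Lambda=\mathrm{diag}\big(1,e^{2\pi\sqrt{-1}/M}\big),\qquad \phi_j=\Lambda^j(|0\ra+|1\ra)/\sqrt2.
$$
Whenever the sites $x,x+1$ of a wire are both occupied, we add the following projection:
$$
\begin{array}{ll}
\mbox{qubit, qubit:}&\mbox{the projection onto }(1\otimes\Lambda)(|01\ra-|10\ra),\\
\mbox{marker, qubit:}&1-\pr{\phi_1},\\
\mbox{qubit, marker:}&1-\pr{\phi_{-1}},\\
\mbox{marker, marker:}&1.
\end{array}
$$
When the clock is outside the round of the wire and site $1$ holds a qubit, we also add $1-\pr{\phi_{1-o}}$ on that qubit.

\medskip
This is a local Hamiltonian on $K+1$ sites, whose dimensions depend only on $k$ and $d_0$. It acts on the data only through the gates, so it preserves $\mr{A}\otimes\mr{D}$.
We take $E$ from Lemma~\ref{gap}.

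\subsection{The spectrum}

\textbf{Proof of Lemma~\ref{simulation}:}
We decompose $\mr{A}\otimes\mr{D}$ into invariant subspaces and treat them in turn.

\medskip
\noindent
\emph{Step 1: violated constraints and wrong particle numbers.}
The penalties commute with $H_W$. Decompose a vector according to the set of occupied sites, and replace each component by its norm.
Every hop is a contraction between components, so this shows that the part of $H_W$ coming from $H_0$ is nonnegative.
The part coming from $V$ has norm $O(\kappa M+\kappa\sqrt K)=o(1)$. So states which violate a constraint have energy at least $1/2\geq E+1/2$.

Assume from now on that all constraints hold. The same comparison, with the clock state recorded as well, bounds $H_W$ from below by the least eigenvalue of $\Hf$ for the same particle numbers.
By Lemma~\ref{gap} this is at least $E+\gamma$, unless all these numbers are $K$. So assume this too.

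\medskip
\noindent
\emph{Step 2: labels.}
The particles of a wire never change their cyclic order. Let $t\in[0,M/2]$ be the net number of particles which have entered the wire at site $1$ during its round, and let $t=0$ outside the round.
It is a function of the clock state. Give the $\rho$-th particle the \emph{label} $\rho-t$ modulo $K$, and give a particle held by the head the remaining label.
Labels are preserved by all moves, so we may fix the label of the marker in each cell.

Let $\Omega'\subset\Omega$ be the set of configurations in which the particles with these labels lie in their respective cells. A state $\xi$ is now a function on $\Omega$ which vanishes outside $\Omega'$.
Its values lie in the tensor product of $\mr{D}$ with the qubits, the latter indexed by their labels.

Join $\omega,\omega'\in\Omega$ by an edge if $(\Hf)_{\omega\omega'}<0$, and put $w_{\omega\omega'}=|(\Hf)_{\omega\omega'}|\psi(\omega)\psi(\omega')$.
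Write $\xi=\psi f$, so that $\|\xi\|=\|f\|_{L^2(\mu)}$. The eigenvalue equation for $\psi$ shows that $\la\xi,(H_W-E)\xi\ra$ is the energy of the checks plus
$$
\mr{E}_\tau(f)=\sum_{\rm edges}w_{\omega\omega'}\|f(\omega)-\tau_{\omega\omega'}f(\omega')\|^2.
$$
Here $\tau_{\omega\omega'}$ is the unitary applied to $\mr{D}$ by the move, and we take $\tau=1$ on edges not contained in $\Omega'$. In particular $H_W\geq E$.
For scalar functions we write $\mr{E}$ for the same form with $\tau=1$. By Lemma~\ref{gap},
\begin{equation}
\label{poincare}
\mr{E}(g)\geq\gamma\,\mathrm{Var}_\mu(g).
\end{equation}
Below, $\xi$ is a unit vector and $e=\la\xi,(H_W-E)\xi\ra$. The function $|f|:\omega\mapsto\|f(\omega)\|$ satisfies $\mr{E}(|f|)\leq e$.

If $\Omega'$ contains no good configuration, then $|f|$ vanishes on a set of measure at least $1/2$, and~(\ref{poincare}) gives $e\geq\gamma/2$.
So assume that it contains one. By the definition of the cells and the bound $0\leq t\leq M/2$, the label of the marker in the cell of $\ell$ then differs from $\ell$ by at most $13M/16$.
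Call this marker \emph{correct} if its label is $\ell$. An incorrect marker has a label which is not congruent to $o$ modulo $M$.

\medskip
\noindent
\emph{Step 3: the checks.}
Fix a wire. Let $P_j$ be the check projection for the particles with labels $j,j+1$, and let $P_0=1-\pr{\phi_{1-o}}$ on the qubit with label $1$.
These operators commute with $\tau$. So the function $g=|P_jf|$ satisfies $\mr{E}(g)\leq e$ and $\int_{A_j}g^2\,d\mu\leq e$.
Lemma~\ref{contact} and~(\ref{poincare}) give
$$
\|P_j\xi\|\leq\eta:=C\sqrt{e/\gamma}\qquad\mbox{for }0\leq j<K.
$$
If $j$ is the label of a qubit, let $D_j=1-\pr{\phi_{j-o}}$ act on it. For two consecutive qubits the unitary $1-2P_j$ is the swap conjugated by $1\otimes\Lambda$, and it conjugates $D_j$ to $D_{j+1}$. Hence
$\|D_{j+1}\xi\|\leq\|D_j\xi\|+2\eta$. Moreover $D_1=P_0$, and $D_{j+1}=P_j$ if $j$ is the label of a correct marker. Therefore
\begin{equation}
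\label{helix}
\|D_j\xi\|\leq CM\eta
\end{equation}
for all qubits preceding the first incorrect marker, or for all qubits if there is no such marker.

Suppose that the first incorrect marker has label $j+1$. If $j$ is the label of a marker, then $P_j=1$ and $\eta\geq1$. Otherwise
$$
D_j+P_j\geq1-|\la\phi_{j-o},\phi_{-1}\ra|\geq1-\cos(\pi/M),
$$
and~(\ref{helix}) gives $\eta\geq c/M^2$. In both cases $e\geq c\gamma/M^4$.

Now let all the markers be correct. They cut the cyclic sequence of the particles of a wire into arcs of $O(M)$ qubits. The state $\bigotimes_j\phi_{j-o}$ of an arc is annihilated by all the checks on this arc.
This includes the check between the labels $K$ and $1$, because $M$ divides $K$. So the projection onto this state commutes with $H_W$.
On its kernel we have $\sum D_j\geq1$, where the sum is over the arc, and~(\ref{helix}) gives $e\geq c\gamma/M^3$.

It remains to treat the subspace on which all markers are correct and each qubit $j$ is in the state $\phi_{j-o}$. Here the checks vanish, and $f$ takes values in $\mr{D}$.

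\medskip
\noindent
\emph{Step 4: a change of gauge.}
In a good configuration the marker with label $\ell$ is within $M/8$ of $2\ell+2t$. It therefore lies in its cell, so $\Omega'$ contains all the good configurations.
It is strictly to the left of its zone if $t=0$, and beyond the site $2\ell+3M/4$ if $t=M/2$.

For a good configuration $\omega$ whose clock is in the round $(i,o)$, let $G(\omega)$ be the product of the following gates $g_{i,x}$:
\begin{enumerate}
\item those with $x$ in a zone of an earlier round of the $i$-th cycle;
\item during the first leg, those with $x$ in a zone of offset $o$ and strictly to the left of the driver's marker in that cell;
\item during the other three legs, all those with $x$ in a zone of offset $o$.
\end{enumerate}
Put $G(\omega)=1$ if the clock is at the base or $\omega$ is not good.

Consider an edge between good configurations. Outside its own round a driver has no marker in a zone, and applies no gate.
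During the first leg of the round the markers of the switch are to the left of the zones, so a hop of a driver's marker applies exactly the gate by which $G$ changes.
During the second and fourth legs the driver's markers are outside the zones. During the third leg the markers of the switch are to the right of the zones, so no gate is applied.
Steps of the clock do not change $G$, except for the last step of the $i$-th cycle, where $G$ changes from $W_i$ to $1$.

Thus, after replacing $f(\omega)$ by $G(\omega)^{-1}f(\omega)$, we may assume that $\tau=\tau^0$ on all edges between good configurations, where $\tau^0$ denotes the unitaries occurring in $\Ht$.
The off-diagonal part of $\Hf$ has norm $O(n)$. So by Lemma~\ref{rigid} and Cauchy--Schwarz, the remaining edges have total weight
\begin{equation}
\label{bad}
\sum w_{\omega\omega'}\leq Cn\cdot n^{-4}=Cn^{-3}.
\end{equation}

\noindent
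\emph{Step 5: removing the remaining edges.}
Write $f=f_1+f_2$, where $f_1=f\cdot\min(1,2/|f|)$. The function $|f_2|=\max(|f|-2,0)$ has energy at most $e$, and its support has measure at most $1/4$.
By~(\ref{poincare}), $\|f_2\|^2\leq2e/\gamma$.

Radial projection onto a ball is $1$-Lipschitz and commutes with unitaries, so $\mr{E}_\tau(f_1)\leq e$.
Since $|f_1|\leq2$, the bound~(\ref{bad}) gives $\mr{E}_{\tau^0}(f_1)\leq e+Cn^{-3}$. Applying the inequality for $\Ht$ in Lemma~\ref{gap} to $\psi f_1$, we conclude that
$$
\mathrm{dist}(\xi,\psi\otimes F)^2\leq C(e+n^{-3})/\gamma.
$$
So $e\geq c\gamma$ whenever $\xi\perp\psi\otimes F$. By the min-max principle, at most $\dim F$ eigenvalues lie below $E+c\gamma$.

If $F$ contains a unit vector, let $f$ equal this vector on the good configurations and zero elsewhere. Then $\|f\|^2\geq1/2$, and $\mr{E}_\tau(f)\leq Cn^{-3}$ by~(\ref{bad}).
So there is an eigenvalue in $[E,E+n^{-2}]$. Collecting the five steps, we obtain the lemma, since $\gamma/M^4\geq c/(n\log^{13}n)$. $\square$

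\section{Applications}
\label{applications}

\subsection{Lower bounds}

\textbf{Proof of Theorem~\ref{lower}:}
Let $\varphi(v)$ be any 3-CNF formula with $m$ clauses. We use the isolation lemma of Valiant and Vazirani~\cite{VV}: if a set of strings has between $2^{j-2}$ and $2^{j-1}$ elements, then with probability at least $1/8$
exactly one of them is mapped to zero by a pairwise independent hash function with values in $\F_2^j$.

Take the hash function $Bv+b$, with a random Toeplitz matrix $B$ and a random vector $b$. Computing it amounts to multiplying polynomials over $\F_2$, which can be done by a circuit of size
$O(m\log m\log\log m)$, see~\cite{Sch}. With one new variable for each gate, the conditions $\varphi(v)$ and $Bv+b=0$ become a 3-CNF formula with $m^{1+o(1)}$ clauses and the same number of solutions.

Produce a large constant number of such formulas for each of the $O(m)$ values of $j$. If $\varphi$ is unsatisfiable, so are all of them.
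Otherwise, with probability at least $9/10$, one of them has exactly one solution. Apply the reduction of Theorem~\ref{main} to each formula. The resulting instances have length $m^{1+o(1)}$ and $1/\Delta=m^{1+o(1)}$.

Run the supposed algorithm $O(\log m)$ times on each instance, stopping it at its time bound, and take majorities. Accept if some answer is positive.
The promise can fail only if $\varphi$ is satisfiable, and then a positive answer is correct. So this decides 3-SAT with bounded error.

In case a) the total time is $\exp(m^{1-\epsilon+o(1)})$. In case b), first append decoupled spins with gap $1$ until $\Delta\geq n^{-a}$, which happens for $n=m^{1/a+o(1)}$.
The total time is then $\exp(m^{1-\epsilon/a+o(1)})$. Both bounds contradict (H). $\square$

\subsection{The algorithm}

Let $U$ be a subspace of a tensor product whose last factor is one site, and let $B$ be an operator on this product. Denote by $\mr{K}(U,B,N,q)$ the span of the vectors
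$$
B^{a_0}L_1B^{a_1}\cdots L_qB^{a_q}u,\qquad u\in U,\quad 0\leq a_j\leq N,
$$
where the $L_j$ are operators on the last site. Its dimension is at most $(d^2(N+1))^{q+1}\dim U$.
Suppose that $B'$ acts on further sites, and that $h$ couples the last site to those sites. Then any word of length at most $N$ in $B+B'$ and $h$, with at most $q$ letters $h$,
maps $U\otimes(\mbox{further sites})$ into $\mr{K}(U,B,N,q)\otimes(\mbox{further sites})$.

\medskip
\noindent
\textbf{Proof of Theorem~\ref{upper}:}
Put $s=\lceil\Delta^{-1}\log^3n\rceil$ and $D=\exp(\Delta^{-1}\log^5n)$. We sweep the chain from the left, $s$ sites at a time, keeping a subspace $S$ of the sites already passed, with $\dim S\leq D$.
Initially $S=\C$. Let $H'$ be the compression of $H$ to $S\otimes(\mbox{remaining sites})$. Each step will raise its ground energy $E'$ by at most $n^{-4}$, with probability at least $1-1/(3n)$.
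Compression does not lower the second eigenvalue, so $H'$ keeps a gap of at least $\Delta/2$. When at most $s$ sites remain we diagonalize $H'$. Since each subspace is contained in the previous one tensored with $s$ sites, the result is a matrix product state.

We describe one step. Number the next sites $1,2,\dots$, let $\mr{V}=S\otimes(\C^d)^{\otimes s}$, and write
$$
H'=H_L+h_0+H_M+h_s+H_R,\qquad H_M=h_1+\dots+h_{s-1}.
$$
Here $H_L$ acts on $S$, the term $h_0$ couples $S$ to site $1$, and $H_R$ acts on the sites after $s$. Let $\psi$ be the ground state of $H'$.

\medskip
\noindent
\emph{Truncation.}
Subtract constants so that $H_L,H_M,H_R$ have least eigenvalue $0$. Let $t=800/\Delta$, and let $\widetilde H$ be obtained by replacing $H_L,H_R$ with $\min(H_L,t)$ and $\min(H_R,t)$.
Let $P$ be the projection onto the space where $H_L\leq t$ and $H_R\leq t$. The operators $H'$ and $\widetilde H$ have the same compression $H_P$ to this space, and its least eigenvalue $\lambda$ is at most $2$.
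Their compressions to the complement are at least $t$, and their off-diagonal blocks have norm at most $2$. So both are at least $(H_P-8/t)\oplus t/2$.

It follows that both have ground energy in $[\lambda-8/t,\lambda]$. The second eigenvalue of $H_P$ is at least that of $H'$. So both operators have second eigenvalue at least
$\lambda+\Delta/2-16/t\geq\lambda+\Delta/4$. Consequently the ground state of $H_P$ has squared overlap at least $24/25$ with $\psi$, and also with the ground state $\widetilde\psi$ of $\widetilde H$.
The angle between $\psi$ and $\widetilde\psi$ is thus less than $1/2$.

\medskip
\noindent
\emph{A subspace with constant overlap.}
Choose a random unit vector $v\in\mr{V}$. The largest Schmidt coefficient of $\widetilde\psi$ is at least $(\dim\mr{V})^{-1/2}$. So with probability at least $1-1/(3n)$ there is a unit vector $v'$ with
$$
|\la v\otimes v',\widetilde\psi\ra|\geq(3n)^{-1/2}/\dim\mr{V}\geq D^{-2}.
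$$
The spectrum of $\widetilde H$ has width $O(s)$. A rescaled Chebyshev polynomial $p$ of degree $N_1=\lceil C\sqrt{s/\Delta}\,\log D\rceil$ therefore equals $1$ at its ground energy and has modulus at most $D^{-3}$ on the rest of its spectrum.
After normalization, $\xi=p(\widetilde H)(v\otimes v')$ has overlap at least $1/2$ with $\psi$.

We locate $\xi$ by the interpolation argument of~\cite{AKLV}. Let $\widetilde H(z)$ be obtained from $\widetilde H$ by replacing $h_j$ with $z_jh_j$ for $1\leq j\leq s$.
Then $p(\widetilde H)$ is the sum of the coefficients of the polynomial $p(\widetilde H(z))$. In each of its monomials some variable $z_j$ has exponent $q\leq N_1/s$.
By interpolation in the other variables, the coefficient of this monomial is a linear combination of coefficients of $z_j^q$, taken with the other variables in $\{0,\dots,N_1\}$.

Let $U_j\subset S\otimes(\C^d)^{\otimes j}$ be the span of the left Schmidt vectors of $v$, so that $\dim U_j\leq d^s$. Let
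$B_{j,z}=\min(H_L,t)+h_0+\sum_{0<i<j}z_ih_i$. We have shown that $\xi\in U\otimes(\mbox{sites after }s)$, where
$$
U=\sum_{j=1}^s\ \sum_{z\in\{0,\dots,N_1\}^s}\mr{K}\big(U_j,B_{j,z},N_1,\lfloor N_1/s\rfloor\big)\otimes(\C^d)^{\otimes(s-j)}.
$$
This space is computed without knowing $v'$, $p$ or $H_R$. Since $\Delta\geq1/n$, we have
$$
\log\dim U\leq C(s+N_1/s)\log n\leq C\Delta^{-1}\log^{9/2}n.
$$

\medskip
\noindent
\emph{Reducing the error.}
Let $\tau=\lceil20\Delta^{-1}\log n\rceil$ and $N_2=n\tau$. The operator $(1-(H'-E')/n)^{N_2}$ is within $n^{-10}$ of $\pr{\psi}$. Expand it according to the number of factors $h_s/n$.
Since $\|1-(H'-h_s-E')/n\|\leq1+1/n$, the terms with more than $10\tau$ such factors have total norm at most
$$
e^\tau\sum_{q>10\tau}\tau^q/q!\leq e^{-\tau}\leq n^{-10}.
$$
Take $S'=\mr{K}(U,H_L+h_0+H_M,N_2,10\tau)$ as the new subspace. Applying the remaining terms to $\xi$ shows that $S'\otimes(\mbox{sites after }s)$ contains a vector within $O(n^{-10})$ of $\psi$.
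So the ground energy rises by less than $n^{-4}$. Also
$$
\log\dim S'\leq\log\dim U+C\Delta^{-1}\log^2n\leq\log D.
$$

Each step takes the span of an explicit list of at most $D$ vectors in a space of dimension at most $Dd^s$. To work with finite precision, replace $v$ and $\min(H_L,t)$ by rational approximations with $O(\log D)$ digits,
which does not affect the overlap estimates. Compute the spans exactly by Gaussian elimination. Then replace $S'$ by the range of a rational isometry within $n^{-10}$ of it, obtained from Householder reflections in rational vectors.
The total time is $D^{O(1)}$. $\square$

\end{document}
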